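\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\interior}{\operatorname{int}}
\newcommand{\vol}{\operatorname{vol}}

\title{A greedy barrier method and the information complexity\\ of mixed-integer convex optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many first-order oracle queries are needed to solve a convex program with $n$ integer and $d\ge1$ continuous variables in the box $[-R,R]^{n+d}$? With $L$ the usual logarithmic accuracy parameter, the best known bounds were $\Omega(2^ndL)$ and $O(2^nd(n+d)L)$. Oertel's centerpoint conjecture, which is open, would improve the upper bound to $O(2^n(n+d)L)$. We prove unconditionally the stronger bound
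\[
O\big(2^n\,[\,dL+n\log(2\min\{n,R\})\,]\big).
\]
Hence the complexity is $\Theta(2^ndL)$ whenever $n=O(d)$, and for all $n$ and $d$ once $dL\ge n\log n$. For pure integer problems it is $\Theta(2^n\log R)$ once $\log R\ge n\log n$. The method applies the greedy construction of Helly-type optimality certificates, due to Basu, Conforti, Cornu\'ejols, Weismantel and Weltge, to a barrier defined by an integral over the dual group of $\Z^n\times\R^d$. We also prove a mixed-integer centerpoint theorem whose constant does not depend on $d$.
\end{abstract}

\section{Introduction}

\subsection{The problem}

Let $n\ge1$, $d\ge0$, $N=n+d$ and $G=\Z^n\times\R^d$. We consider
\begin{equation}\label{eq:problem}
\min\{f(x):x\in C\cap G\},
\end{equation}
where $f:\R^N\to\R$ is convex and $C$ is closed and convex. The instance is accessible only through a \emph{first-order oracle}, which answers two kinds of queries at a point $p$. A separation query either confirms $p\in C$ or returns $a$ with $\ip{a}{x-p}<0$ for all $x\in C$. A subgradient query returns $f(p)$ and an element of $\partial f(p)$. An \emph{$\eps$-solution} is a point of $C\cap G$ whose value is within $\eps$ of the optimum.

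A \emph{fiber cube of radius $r$} is a set $\{z\}\times(y+(-r,r)^d)$ with center $(z,y)\in G$. For $d=0$ it is a single lattice point. We use the standard class $\mathcal I_{n,d,R,\rho,M}$ of \cite{Basu,BJKM}, which consists of the instances such that
\begin{enumerate}
\item[(i)] $C\subseteq[-R,R]^N$;
\item[(ii)] if $(z^*,y^*)$ is optimal, then $C\cap(\{z^*\}\times\R^d)$ contains a fiber cube of radius $\rho$;
\item[(iii)] $f$ is $M$-Lipschitz for $\|\cdot\|_\infty$ on $\{z\}\times[-R,R]^d$, for each $z\in\Z^n\cap[-R,R]^n$.
\end{enumerate}
The \emph{information complexity} is the least worst-case number of queries with which a deterministic strategy finds an $\eps$-solution or detects infeasibility. Computation between queries is free.

Logarithms are natural, and all implied constants are absolute. To exclude degenerate parameters we assume $R\ge2$, $0<\rho\le R$ and $0<\eps\le M$. Put
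\[
L=\log\frac{MR}{\min\{\rho,1\}\,\eps}\quad\text{if }d\ge1,
\qquad\qquad L=\log R\quad\text{if }d=0.
\]
In both cases $L\ge\log R$. Lower bounds are understood for $L$ larger than an absolute constant.

\subsection{Previous results}

Without integer variables the complexity is $\Theta(dL)$, by the classical work of Nemirovski and Yudin \cite{NY}. With integer variables, the best known bounds were as follows.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|l|l}
 & lower bound & upper bound\\ \hline
$d\ge1$ & $\Omega(2^ndL)$ \ \cite[Corollary 8]{BJKM} & $O(2^nd(n+d)L)$ \ \cite{Oertel,BO,Basu}\\
$d=0$ & $\Omega(2^n\log R)$ \ \cite{BO}, \cite[Theorem 4.2]{Basu} & $O(2^nn\log R)$ \ \cite{BO,Basu}
\end{tabular}
\end{center}
The lower bounds hold for every deterministic strategy, for a suitable choice of valid oracle answers.

The upper bounds use centerpoints for the mixed-integer volume
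\[
\mu(C)=\sum_{z\in\Z^n}\vol_d\{y:(z,y)\in C\}.
\]
The Helly number of $G$ is $2^n(d+1)$ \cite{AW}. As a consequence, there is a point of $C\cap G$ such that every closed halfspace containing it captures a fraction at least $1/(2^n(d+1))$ of $\mu(C)$ \cite{BO}. Oertel \cite[Conjecture 4.1.20]{Oertel} conjectured that the fraction can be raised to $2^{-n}(d/(d+1))^d\ge2^{-n}/e$. This would give an $O(2^n(n+d)L)$ query bound.

Basu, Jiang, Kerger and Molinaro \cite{BJKM} leave open the linear gap between the two query bounds, and point to Oertel's conjecture as the way to resolve it. The conjecture is known for sets with a large projection onto $\R^n$ \cite{BO,CS,CB1}, and for three slices in $\Z\times\R^2$ \cite{CB2}. In general, $1/(2^n(d+1))$ has remained the best known fraction; see \cite{CB2}.

\subsection{New results}

\begin{thm}\label{thm:main}
There is a deterministic strategy that, for every instance in $\mathcal I_{n,d,R,\rho,M}$ and all valid oracle answers, finds an $\eps$-solution or correctly reports infeasibility after
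\[
O\Big(2^n\big[(d+1)L+n\log(2\min\{n,R\})\big]\Big)
\]
queries. It queries only points of $G\cap[-R,R]^N$. For $d=0$ the solution is exactly optimal.
\end{thm}

Since $\log R\le L$, this is always $O(2^n(n+d)L)$, the bound that Oertel's conjecture would give. It is stronger than that bound, because $n$ no longer multiplies $L$ inside the bracket. Together with the lower bounds in the table, it gives the following.

\begin{cor}\label{cor:tight}
For $d\ge1$ the information complexity is $\Theta(2^ndL)$ if $n=O(d)$, and also, for arbitrary $n$ and $d$, if $dL=\Omega(n\log n)$. For $d=0$ it is $\Theta(2^n\log R)$ if $\log R=\Omega(n\log n)$.
\end{cor}

In particular, the coefficient of $L$ as $L\to\infty$ is $\Theta(2^n(d+1))$, uniformly in $n$ and $d$.

Our second theorem is independent of the first. It proves Oertel's conjecture up to a factor $O(n)$, however many continuous variables there are.

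\begin{thm}\label{thm:center}
Let $d\ge1$ and let $C\subseteq\R^N$ be compact and convex with $\mu(C)>0$. There is $p\in C\cap G$ such that every closed halfspace $H$ containing $p$ satisfies
\[
\mu(C\cap H)\ge\frac{\mu(C)}{134\,(n+1)\,2^n}.
\]
\end{thm}

\paragraph{What is not proved.}
We do not prove Oertel's conjecture itself. When $n$ is much larger than $d$ and also $(d+1)L=o(n\log n)$, the second term in Theorem~\ref{thm:main} can dominate, and we do not know whether it is necessary. The gap in that range is $O(n/(d+1))$, compared with $n+d$ before. We make no claim about running time.

\subsection{The idea}

Basu, Conforti, Cornu\'ejols, Weismantel and Weltge \cite{BCCWW} construct optimality certificates over a set $S$ greedily. They take a point of $S$ that minimizes a convex function in the interior of the current polyhedron, cut through that point, and repeat. Minimality forces the chosen points to be the vertices of a polytope that contains no other point of $S$, so their number is at most the Helly number of $S$. For $S=\Z^n$ the last step is the parity argument familiar from the Doignon--Bell--Scarf theorem \cite{Doignon,Bell,Scarf}: two points that are congruent modulo $2$ have an integral midpoint.

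This procedure is not an oracle algorithm, since its first step already solves the problem. We apply the same greedy rule to a \emph{known} function, a barrier $\Phi_P$ of the current polyhedron $P$, and let the oracle choose the cuts. The barrier has two properties:
\begin{itemize}
\item two near-minimizers of the same parity are close in a certain Hilbert space, because otherwise their midpoint would be better than the minimum (Lemma~\ref{lem:mid});
\item a point that has been cut off is far from every surviving point (Lemma~\ref{lem:sep}).
\end{itemize}
So each parity class is queried at most once before the minimum of the barrier grows by a constant factor. This takes at most $2^n$ queries, without the factor $d+1$ in the Helly number.

For $n=0$, the function $\log\Phi_P$ is, up to an additive constant, the universal barrier of Nesterov and Nemirovskii \cite{NN}. Measuring progress by the minimum of a barrier is also the approach of Vaidya \cite{Vaidya}. Our new ingredient is to integrate over the dual group of $G$. This keeps the barrier bounded at the solution even when $P$ is arbitrarily thin in the integer directions.

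\section{Reduction to a cutting game}

In round $t$ of the \emph{cutting game}, a player chooses $p_t\in G\cap[-R,R]^N$ and an adversary answers with an arbitrary $a_t\in\R^N$.

\begin{thm}\label{thm:game}
Let $0<r\le R$. The player has a deterministic strategy that stops after
\[
O\Big(2^n\Big[d\log\frac{3R}{r}+\log R+n\log(2\min\{n,R\})\Big]\Big)
\]
rounds with the following guarantee. For every fiber cube $Z\subseteq[-R,R]^N$ of radius $r$, there are a point $x\in Z$ and a round $t$ with $\ip{a_t}{x-p_t}\ge0$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:game}]
Put $\tau=\eps/(2MR)<1$ and play the game with $r=\tau\rho$. If $p_t\notin C$, let $a_t$ be the separating vector. If $p_t\in C$, let $a_t$ be the subgradient. Each round costs at most two queries. Output the best feasible $p_t$, or report infeasibility if there is none.

Suppose the instance is feasible. By compactness it has an optimal solution $x^*$. Let $Z_0$ be the cube from (ii), and put $Z=(1-\tau)x^*+\tau Z_0$. This is a fiber cube of radius $r$ contained in $C$. By (iii), $f\le f(x^*)+2MR\tau=f(x^*)+\eps$ on $Z$. For $d=0$ we have $Z=\{x^*\}$.

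Take $x\in Z$ and $t$ with $\ip{a_t}{x-p_t}\ge0$. Since $x\in C$, the vector $a_t$ did not come from a separation query. Hence $p_t\in C$ and $a_t\in\partial f(p_t)$, which gives $f(p_t)\le f(x)$. So the output is correct.

Finally, $\log R\le L$, and for $d\ge1$ we have $3R/r=6(R/\rho)(MR/\eps)\le6e^{2L}$.
\end{proof}

\section{The barrier}

Let
\[
P_1=(-\lfloor R\rfloor-1,\lfloor R\rfloor+1)^n\times(-R,R)^d .
\]
This open box contains every fiber cube that lies in $[-R,R]^N$, and $P_1\cap G\subseteq[-R,R]^N$. Call a pair $(P,p)$ \emph{admissible} if $P\subseteq P_1$ is open and convex and $p\in P\cap G$. Write $h_B(\xi)=\sup_{x\in B}\ip{\xi}{x}$ for the support function of a set $B$. For an admissible pair, $P-p$ is a neighborhood of $0$ inside $[-3R,3R]^N$. Hence, for some $c=c(P,p)>0$,
\begin{equation}\label{eq:support}
c\|\xi\|_1\le h_{P-p}(\xi)\le3R\|\xi\|_1\qquad(\xi\in\R^N).
\end{equation}

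The dual group of $G$ is
\[
\widehat G=\R^N/(2\pi\Z^n\times\{0\})=(\R/2\pi\Z)^n\times\R^d .
\]
We give it the product of the Haar probability measure on the torus and Lebesgue measure on $\R^d$. We regard each $\theta\in\widehat G$ as a coset in $\R^N$. For $p\in G$, the number $\ip{\theta}{p}$ is well defined modulo $2\pi$. For an admissible pair define
\[
g_{P,p}(\theta)=\min_{\xi\in\theta}h_{P-p}(\xi),\qquad
\Psi_{P,p}(\theta)=e^{-g_{P,p}(\theta)}\,e^{i\ip{\theta}{p}},\qquad
\Phi_P(p)=\int_{\widehat G}e^{-2g_{P,p}(\theta)}\,d\theta .
\]
By \eqref{eq:support}, the minimum is attained, $g_{P,p}$ is nonnegative and Lipschitz with compact sublevel sets, and $0<\Phi_P(p)<\infty$. Throughout, $\|\cdot\|$ is the norm of $L^2(\widehat G)$, so that $\Phi_P(p)=\|\Psi_{P,p}\|^2$.

We will use the elementary integrals
\begin{equation}\label{eq:integrals}
\frac1{2\pi}\int_{-\pi}^{\pi}e^{-6R|s|}\,ds=\frac{1-e^{-6\pi R}}{6\pi R}\ge\frac1{20R},
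\qquad\int_\R e^{-6R|s|}\,ds=\frac1{3R}.
\end{equation}

\begin{lem}\label{lem:basic}
Let $(P,p)$ be admissible.
\begin{enumerate}
\item[(a)] If $(P',p)$ is admissible and $P'\subseteq P$, then $\Phi_{P'}(p)\ge\Phi_P(p)$.
\item[(b)] $\Phi_P(p)\ge(20R)^{-n}(3R)^{-d}$.
\item[(c)] If $P$ contains the fiber cube of radius $r$ centered at $p$, then $\Phi_P(p)\le r^{-d}$.
\item[(d)] If $0<\delta<1/2$, $u\in G$ and $p\pm u/\delta\in P$, then $\Phi_P(p\pm u)\le4^{\delta N}\Phi_P(p)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) holds because $h_{P'-p}\le h_{P-p}$. Part (b) follows from \eqref{eq:support} and \eqref{eq:integrals}, using representatives in $[-\pi,\pi)^n\times\R^d$.

In (c), we have $h_{P-p}(\xi)\ge r\|\zeta\|_1$, where $\zeta$ consists of the last $d$ coordinates of $\xi$. These coordinates are constant on each coset. Hence $\Phi_P(p)\le\int_{\R^d}e^{-2r\|\zeta\|_1}d\zeta=r^{-d}$.

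For (d), write $g=g_{P,p}$. The points $p\pm u$ lie in $P\cap G$ by convexity. The hypothesis gives $|\ip{\xi}{u}|\le\delta h_{P-p}(\xi)$ for all $\xi$, so $g_{P,p\pm u}\ge(1-\delta)g$.

The set $\{g\le s\}$ is the image of $\{h_{P-p}\le s\}$ in $\widehat G$. By homogeneity, it is therefore the image of $\{2g\le s\}$ under the map $\theta\mapsto2\theta$. This map multiplies the measure of a compact set by at most $2^N$: lift the set to a fundamental domain, dilate by $2$, and project back, noting that projection does not increase measure. Integrating the measures of the sublevel sets against $e^{-s}ds$ on $(0,\infty)$ gives $\int e^{-g}\le2^N\int e^{-2g}$. By H\"older's inequality,
\[
\Phi_P(p\pm u)\le\int e^{-2(1-\delta)g}\le\Big(\int e^{-2g}\Big)^{1-2\delta}\Big(\int e^{-g}\Big)^{2\delta}\le4^{\delta N}\Phi_P(p).\qedhere
\]
\end{proof}

The \emph{parity class} of $(z,y)\in G$ is $z\bmod2$. There are $2^n$ classes, and the midpoint of two points in the same class lies in $G$.

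\begin{lem}[Midpoints]\label{lem:mid}
Let $(P,p)$ and $(P',p')$ be admissible, with $P'\subseteq P$ and with $p,p'$ in the same parity class. Put $m=(p+p')/2\in P\cap G$. Then both $\|\Psi_{P,p}-\Psi_{P,m}\|^2$ and $\|\Psi_{P',p'}-\Psi_{P,m}\|^2$ are at most
\[
\tfrac32\big(\Phi_P(p)+\Phi_{P'}(p')-2\Phi_P(m)\big).
\]
\end{lem}

\begin{proof}
Fix $\theta$ and choose $\xi\in\theta$ with $g_{P,m}(\theta)=h_{P-m}(\xi)$. Put $s=\ip{\xi}{p-m}=-\ip{\xi}{p'-m}$. Using the same $\xi$ in the other two minima, and $P'\subseteq P$, we get
\[
g_{P,p}(\theta)\le g_{P,m}(\theta)-s,\qquad g_{P',p'}(\theta)\le g_{P,m}(\theta)+s.
\]
Therefore
\[
\Psi_{P,p}(\theta)=\alpha e^{is}\,\Psi_{P,m}(\theta),\qquad
\Psi_{P',p'}(\theta)=\beta e^{-is}\,\Psi_{P,m}(\theta),
\]
with real numbers $\alpha\ge e^s$ and $\beta\ge e^{-s}$. Since $\alpha+\beta\ge2\cosh s\ge2+s^2$,
\[
\alpha^2+\beta^2-2=(\alpha-1)^2+(\beta-1)^2+2(\alpha+\beta-2)\ge(\alpha-1)^2+(\beta-1)^2+2s^2 .
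\]
By the triangle and Cauchy--Schwarz inequalities,
\[
|\alpha e^{is}-1|^2\le(|\alpha-1|+|s|)^2\le\tfrac32\big((\alpha-1)^2+2s^2\big)\le\tfrac32(\alpha^2+\beta^2-2).
\]
The same bound holds for $|\beta e^{-is}-1|^2$. After multiplication by $|\Psi_{P,m}(\theta)|^2$, this says that both $|\Psi_{P,p}-\Psi_{P,m}|^2$ and $|\Psi_{P',p'}-\Psi_{P,m}|^2$ are pointwise at most
\[
\tfrac32\big(|\Psi_{P,p}|^2+|\Psi_{P',p'}|^2-2|\Psi_{P,m}|^2\big).
\]
Integrating over $\widehat G$ finishes the proof.
\end{proof}

\begin{lem}[Separation]\label{lem:sep}
Let $(P,p)$ and $(P',p')$ be admissible, and suppose that $P'\subseteq\{x:\ip{a}{x-p}<0\}$ for some $a\in\R^N$. Then
\[
\|\Psi_{P,p}-\Psi_{P',p'}\|^2\ge\Phi_{P'}(p')/25 .
\]
\end{lem}

\begin{proof}
Put $w=p-p'\in G$ and $g=g_{P',p'}$. Since $p'\in P'$, we have $\ip aw>0$. Rescale $a$ so that $\ip aw=\pi/2$. Then $h_{P'-p'}(a)\le\pi/2$. Support functions are subadditive, so $g(\theta+a)\le g(\theta)+\pi/2$ for every $\theta$. By translation invariance of the measure,
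\[
I:=\int e^{-2g(\theta)}\sin^2\ip{\theta}{w}\,d\theta
=\int e^{-2g(\theta+a)}\cos^2\ip{\theta}{w}\,d\theta
\ge e^{-\pi}\big(\Phi_{P'}(p')-I\big).
\]
Thus $I\ge\Phi_{P'}(p')/(1+e^\pi)\ge\Phi_{P'}(p')/25$.

The imaginary part of $e^{-i\ip{\theta}{p}}\big(\Psi_{P,p}(\theta)-\Psi_{P',p'}(\theta)\big)$ is $e^{-g(\theta)}\sin\ip{\theta}{w}$. Hence $\|\Psi_{P,p}-\Psi_{P',p'}\|^2\ge I$.
\end{proof}

These lemmas already suffice for the bound $O(2^n(n+d)L)$. To go further, we show that when the barrier is very small, many parity classes occur close to $p$. A single query will then account for all of them. Fix
\[
\eta=\frac1{4000},\qquad\delta=\frac{\eta}{2N},\qquad\Lambda=\frac{n^{5/2}}{\delta},
\qquad U(P,p)=\{u\in G:\ p\pm u/\delta\in P\}.
\]

We need one result from the geometry of numbers. For an origin-symmetric convex body $K_0\subseteq\R^n$, let $\lambda_j(K_0)$ be the least $\lambda$ such that $\lambda K_0$ contains $j$ linearly independent vectors of $\Z^n$. With $K_0^\circ$ the polar body,
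\begin{equation}\label{eq:transference}
\lambda_j(K_0)\,\lambda_{n+1-j}(K_0^\circ)\le n^{3/2}\qquad(1\le j\le n).
\end{equation}
Banaszczyk's transference theorem \cite{Ban} gives this with the bound $n$ when $K_0$ is an ellipsoid. The general case follows by taking a John ellipsoid $E\subseteq K_0\subseteq\sqrt n\,E$.

\begin{lem}[Nearby classes]\label{lem:classes}
For every admissible $(P,p)$ there is $k\in\{0,\dots,n\}$ such that $U(P,p)$ meets at least $2^k$ parity classes and
\[
\Phi_P(p)\ge(50\Lambda)^{-(n-k)}(20R)^{-k}(3R)^{-d}.
\]
\end{lem}

\begin{proof}
Let $B$ be the closure of $P-p$, let $K=B\cap(-B)$, and let $K_0$ be the projection of $K$ onto $\R^n$. Then $U(P,p)=G\cap\delta\interior K$, and $\interior K$ projects onto $\interior K_0$. Let $k$ be the number of indices $j$ with $\lambda_j(K_0)<\delta/n$.

\emph{The classes.} Choose linearly independent $v_1,\dots,v_k\in\Z^n\cap(\delta/n)\interior K_0$, and let $W$ be their linear span. The lattice $W\cap\Z^n$ is a direct summand of $\Z^n$ of rank $k$, so it meets $2^k$ classes modulo $2$. By subtracting even multiples of the $v_j$, we find in each of these classes an integer vector $\sum_jc_jv_j$ with all $|c_j|\le1$. This vector lies in $\delta\interior K_0$, so it is the projection of an element of $U(P,p)$.

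\emph{The bound on $\Phi$.} For $k=n$ this is Lemma~\ref{lem:basic}(b). Let $k<n$. Then $\lambda_{k+1}(K_0)\ge\delta/n$, so \eqref{eq:transference} gives linearly independent $b_1,\dots,b_{n-k}\in\Z^n\cap\Lambda K_0^\circ$. Since $h_K((b_j,0))=h_{K_0}(b_j)$ and $0\in B^\circ$,
\[
(b_j,0)/\Lambda\in K^\circ=\conv(B^\circ\cup-B^\circ)\subseteq B^\circ-B^\circ .
\]
Hence there is $\xi_j\in B^\circ$ with $\xi_j+(b_j,0)/\Lambda\in B^\circ$. By convexity,
\begin{equation}\label{eq:segment}
h_B\big(\xi_j+s(b_j,0)\big)\le1\qquad(0\le s\le1/\Lambda).
\end{equation}

Complete $b_1,\dots,b_{n-k}$ to a basis of $\R^n$ with standard unit vectors $b_{n-k+1},\dots,b_n$. A nonsingular integer matrix induces a surjective endomorphism of the torus, and such a map pushes the Haar probability measure forward to itself. So the map $T:\widehat G\to\widehat G$ given by
\[
T(s,\zeta)=\sum_{j\le n-k}\xi_j+\Big(\sum_{j\le n}s_jb_j,\ \zeta\Big)
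\]
satisfies $\Phi_P(p)=\int e^{-2g_{P,p}\circ T}$.

Restrict this integral to $s_j\in[0,1/\Lambda]$ for $j\le n-k$ and $s_j\in[-\pi,\pi)$ for $j>n-k$. On this set, subadditivity, \eqref{eq:segment} and \eqref{eq:support} give
\[
g_{P,p}(T(s,\zeta))\le(n-k)+3R\sum_{j>n-k}|s_j|+3R\|\zeta\|_1 .
\]
By \eqref{eq:integrals}, $\Phi_P(p)\ge(2\pi e^2\Lambda)^{-(n-k)}(20R)^{-k}(3R)^{-d}$. Finally, $2\pi e^2<50$.
\end{proof}

\section{The greedy strategy: proof of Theorem~\ref{thm:game}}

Starting from $P_1$, do the following for $t=1,2,\dots$
\begin{enumerate}
\item Let $\phi_t=\inf\{\Phi_{P_t}(p):p\in P_t\cap G\}$, with $\inf\emptyset=\infty$. If $\phi_t>r^{-d}$, stop.
\item Play a point $p_t\in P_t\cap G$ with $\Phi_{P_t}(p_t)\le(1+\eta)\phi_t$, chosen by any fixed rule, and receive $a_t$.
\item Put $P_{t+1}=P_t\cap\{x:\ip{a_t}{x-p_t}<0\}$.
\end{enumerate}
Step 2 is possible because $\phi_t>0$ by Lemma~\ref{lem:basic}(b). The sequence $\phi_t$ is nondecreasing by Lemma~\ref{lem:basic}(a).

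When the strategy stops, $P_t$ contains no fiber cube of radius $r$, by Lemma~\ref{lem:basic}(c). Every such cube in $[-R,R]^N$ lies in $P_1$, so one of its points was removed by a cut. This is the required guarantee.

It remains to count the rounds. For each round $t$ that is played, let $U_t=U(P_t,p_t)$, and let $k_t$ be the integer given by Lemma~\ref{lem:classes} for $(P_t,p_t)$. The next lemma is our counterpart of the Helly bound in \cite{BCCWW}.

\begin{lem}\label{lem:phase}
Let $\phi>0$, and let $J$ be the set of played rounds $t$ with $\phi\le\phi_t\le(1+\eta)\phi$. Then
\[
\sum_{t\in J}2^{k_t}\le2^n .
\]
\end{lem}

\begin{proof}
The set $p_t+U_t$ meets at least $2^{k_t}$ parity classes. So it suffices to show that no class meets both $p_s+U_s$ and $p_t+U_t$ when $s<t$ are in $J$.

Put $\gamma=(1+\eta)^3-1$, and note that $\gamma<1/1200$. We have $4^{\delta N}=2^\eta\le1+\eta$. Thus Lemma~\ref{lem:basic}(d) and the choice of $p_t$ give
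\begin{equation}\label{eq:near}
\Phi_{P_t}(p_t\pm u)\le(1+\gamma)\phi\qquad(t\in J,\ u\in U_t).
\end{equation}
Apply Lemma~\ref{lem:mid} to $(P_t,p_t+u)$ and $(P_t,p_t-u)$. The midpoint is $p_t$, and $\Phi_{P_t}(p_t)\ge\phi$. Hence
\begin{equation}\label{eq:close}
\|\Psi_{P_t,p_t+u}-\Psi_{P_t,p_t}\|\le\sqrt{3\gamma\phi}\qquad(t\in J,\ u\in U_t).
\end{equation}

Now suppose that $s<t$ are in $J$, and that $q\in p_s+U_s$ and $q'\in p_t+U_t$ have the same parity. Since $P_t\subseteq P_s$, their midpoint $m$ lies in $P_s\cap G$. It was therefore a candidate in round $s$, and so $\Phi_{P_s}(m)\ge\phi_s\ge\phi$. Lemma~\ref{lem:mid} and \eqref{eq:near} give
\[
\|\Psi_{P_s,q}-\Psi_{P_s,m}\|\le\sqrt{3\gamma\phi},\qquad
\|\Psi_{P_t,q'}-\Psi_{P_s,m}\|\le\sqrt{3\gamma\phi}.
\]
Combine these with \eqref{eq:close} for $s$ and for $t$. The triangle inequality yields
\[
\|\Psi_{P_s,p_s}-\Psi_{P_t,p_t}\|^2\le48\gamma\phi<\phi/25 .
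\]
On the other hand, $P_t\subseteq\{x:\ip{a_s}{x-p_s}<0\}$. By Lemma~\ref{lem:sep}, the left side is at least $\Phi_{P_t}(p_t)/25\ge\phi/25$. This is a contradiction.
\end{proof}

To finish the count, put
\[
V_t=-\log\big((3R)^d\phi_t\big),\qquad D=d\log\frac{3R}r,\qquad\ell=\log(20R),\qquad A=n\log\min\{20R,50\Lambda\}.
\]
In every played round,
\begin{equation}\label{eq:range}
-D\le V_t\le A+k_t\ell+\eta .
\end{equation}
The left inequality is $\phi_t\le r^{-d}$. For the right one, use $\phi_t\ge e^{-\eta}\Phi_{P_t}(p_t)$, together with Lemma~\ref{lem:basic}(b) if $20R\le50\Lambda$, and with Lemma~\ref{lem:classes} otherwise.

Let $\omega=\log(1+\eta)$, an absolute constant. Lemma~\ref{lem:phase} says that $\sum2^{k_t}\le2^n$, where the sum runs over the rounds whose $V_t$ lies in any given interval of length $\omega$. We split the rounds into two kinds.
\begin{itemize}
\item The rounds with $V_t\le A+\eta$ number at most $2^n\big(1+(A+\eta+D)/\omega\big)$.
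\item For an integer $j\ge1$, the rounds with $(j-1)\ell<V_t-A-\eta\le j\ell$ have $k_t\ge j$ by \eqref{eq:range}. They number at most $2^{n-j}(1+\ell/\omega)$.
\end{itemize}
Summing over $j$, we see that the strategy stops after at most
\[
2^n\Big(2+\frac{A+D+\ell+\eta}{\omega}\Big)
\]
rounds. Finally, $50\Lambda=4\cdot10^5\,n^{7/2}(1+d/n)$ and $n\log(1+d/n)\le d\le D$. Therefore
\[
A\le D+O\big(n\log(2\min\{n,R\})\big).
\]
This proves Theorem~\ref{thm:game}, and with it Theorem~\ref{thm:main} and Corollary~\ref{cor:tight}. \qed

\section{Centerpoints: proof of Theorem~\ref{thm:center}}

We use two classical facts. By Gr\"unbaum's inequality \cite{Grunbaum}, a closed halfspace containing the centroid of a convex body contains at least a $1/e$ fraction of its volume. By the Brunn--Minkowski inequality, the fiber volumes $v(z)=\vol_d\{y:(z,y)\in C\}$ satisfy
\begin{equation}\label{eq:BM}
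v\Big(\frac{z+z'}2\Big)\ge\sqrt{v(z)v(z')},
\end{equation}
and the same holds for every convex subset of $C$.

Scale the continuous coordinates so that $\mu(C)=\sum_{z\in\Z^n}v(z)=1$. Suppose that every point of $C\cap G$ lies in a closed halfspace $H$ with $\mu(C\cap H)\le\Delta$, and call such halfspaces \emph{light}. It suffices to show that $\Delta>1/(134(n+1)2^n)$.

For $\tau>0$ and a class $c\in\Z^n/2\Z^n$, let $\nu_c(\tau)$ be the number of $z\in c$ with $v(z)\ge\tau$. For $m\in\Z^n$, let $q_m(\tau)$ be the number of ordered pairs $(z,z')$ of integer points with $z+z'=2m$ and $v(z),v(z')\ge\tau$. Then
\begin{equation}\label{eq:pairs}
\sum_mq_m(\tau)=\sum_c\nu_c(\tau)^2,\qquad\sum_c\int_0^\infty\nu_c(\tau)\,d\tau=1 .
\end{equation}
By \eqref{eq:BM}, $q_m(\tau)=0$ for $\tau>v(m)$.

\paragraph{Step 1: few pairs share a midpoint.}
Fix $m$ and $0<\tau\le v(m)$. Repeatedly remove from $C$ a light halfspace containing the centroid of what remains of the fiber over $m$, until that fiber has volume less than $\tau/2$. By Gr\"unbaum's inequality, the number of steps is at most
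\[
1+\frac{\log(2v(m)/\tau)}{\log(e/(e-1))}\le3\Big(1+\log\frac{v(m)}\tau\Big).
\]
The remaining set is convex. By \eqref{eq:BM} for this set, in each pair counted by $q_m(\tau)$ at least one fiber now has volume less than $\tau/2$. That fiber has lost volume at least $\tau/2$. There are at least $q_m(\tau)/2$ unordered pairs, and they are disjoint. Comparing with the total mass removed gives
\[
\frac{\tau\,q_m(\tau)}4\le3\Delta\Big(1+\log\frac{v(m)}\tau\Big).
\]
Integrate over $0<\tau\le v(m)$, using $\int_0^v(1+\log(v/\tau))\,d\tau=2v$, and sum over $m$. By \eqref{eq:pairs},
\begin{equation}\label{eq:energy}
\sum_c\int_0^\infty\tau\,\nu_c(\tau)^2\,d\tau\le24\Delta .
\end{equation}

\paragraph{Step 2: few scales matter in each class.}
Ignore the classes on which $v$ vanishes. Let $z_c$ maximize $v$ on the class $c$, and put $\tau_c=v(z_c)$ and $\sigma=2^{-n-1}$. The map $z\mapsto(z+z_c)/2$ sends $c$ injectively into $\Z^n$. So, by \eqref{eq:BM},
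\[
\int_0^{\sigma^2\tau_c}\nu_c(\tau)\,d\tau=\sum_{z\in c}\min\{v(z),\sigma^2\tau_c\}
\le\sigma\sum_{z\in c}\sqrt{v(z)\tau_c}\le\sigma\sum_{z\in c}v\Big(\frac{z+z_c}2\Big)\le\sigma .
\]
These integrals sum to at most $1/2$ over all classes. By \eqref{eq:pairs}, the Cauchy--Schwarz inequality and \eqref{eq:energy},
\[
\frac14\le\Big(\sum_c\int_{\sigma^2\tau_c}^{\tau_c}\nu_c(\tau)\,d\tau\Big)^2
\le\Big(\sum_c\int_{\sigma^2\tau_c}^{\tau_c}\frac{d\tau}\tau\Big)\cdot24\Delta
\le48(\log2)(n+1)2^n\Delta .
\]
Since $192\log2<134$, the theorem follows. \qed

\end{document}
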